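\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wgt}{wgt}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Mf}{\mathsf{M}}
\newcommand{\Ai}{\mathfrak{a}}

\begin{document}

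\title[Noncommutative duality and edge universality]{Noncommutative ordinary vs fully simple duality and a proof of edge universality for polynomials in GUE matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the ordinary vs fully simple duality from one matrix to several noncommuting matrices. This gives closed functional relations between joint moments and joint free cumulants of all orders and genera. We apply them to an arbitrary noncommutative polynomial in independent $N\times N$ GUE matrices. We prove that its norm converges at the optimal rate $N^{-2/3+o(1)}$. In the self-adjoint case we prove that at every square-root edge of the spectrum the eigenvalues converge to a finite union of rescaled Airy processes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper starts from the question of what remains of the ordinary vs fully simple duality of Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{BDKS} when one random matrix is replaced by several that do not commute.

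For one matrix the theory is well developed. Borot and Garcia-Failde \cite{BGF} related fully simple maps to free cumulants. The formulas of \cite{BDKS} led in \cite{BCGLS} to the functional relations for higher order free cumulants asked for in \cite{CMSS}, and then to the $x$--$y$ swap in topological recursion \cite{ABDKS}; see \cite{HLW} for a recent extension. These formulas come from vertex operators acting on symmetric functions, so they see the eigenvalues of a single matrix. They do not reach a general polynomial in several matrices, which is the basic object of free probability.

We prove a duality for any number of matrices (Theorem~\ref{th:duality}). The arguments of the $n$-point functions become tuples of matrices. Each ordinary function is a finite sum over ribbon graphs whose weights are built from the fully simple functions.

As in the one-matrix case, the duality gives control of singularities. We use it to answer two questions about a polynomial $p$ in independent GUE matrices which, as far as we know, were open. The first is the rate of convergence of the norm in the theorem of Haagerup and Thorbj\o rnsen \cite{HT}. The best general rate was $N^{-1/2+o(1)}$ \cite{Par,CGvH}, and the optimal one is asked for in \cite{vH}. We obtain $N^{-2/3+o(1)}$ for every $p$ (Theorem~\ref{th:rate}). The second is Tracy--Widom universality. We determine the limiting point process at every edge where the limiting density vanishes as a square root, with no further assumption on $p$ (Theorem~\ref{th:Airy}).

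Several of our tools are borrowed. The reduction of maps to finitely many graphs by removing trees and chains, and its use at the spectral edge, are due to Okounkov \cite{Ok}; see also \cite{FS}. For combinatorial approaches to the one-matrix duality see \cite{BCG,Lio}. The method of high traces is Soshnikov's \cite{Sos}, and linearisation comes from \cite{HT,And}. Our fully simple variables play the role of the matrix-valued non-backtracking weights of \cite{BC}. The main new points are that the graph weights can be bounded by a spectral radius which always has a gap of square-root size (Section~\ref{sec:rate}), and that the critical modes at an edge form a sum of matrix algebras (Lemma~\ref{lem:algebra}).

\subsection{Organisation of the paper}
Section~\ref{sec:graphs} recalls joint free cumulants and writes moments as sums over graphs. Section~\ref{sec:GUE} reviews polynomials in GUE matrices and states our results about them. In Section~\ref{sec:duality} we formulate and prove the duality. Sections~\ref{sec:rate} and~\ref{sec:edge} deduce the results of Section~\ref{sec:GUE} from it.

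\begin{remark}
Of the dualities in \cite{BDKS} we extend the one with content weight $1+y$, which governs maps and free probability. It holds for arbitrary correlators, but the probabilistic theorems are proved for GUE matrices only. At edges that are not of square-root type we do not identify the local statistics.
\end{remark}

\section{Free cumulants and sums over graphs}\label{sec:graphs}

Fix $d\ge1$. A \emph{word} is a finite sequence of letters from $\{1,\dots,d\}$, nonempty unless we say otherwise. For $v=j_1\dots j_\ell$ and a $d$-tuple $X$ put $|v|=\ell$, $\bar v=j_\ell\dots j_1$ and $X_v=X_{j_1}\cdots X_{j_\ell}$. Put $X_\emptyset=1$.

A \emph{system of correlators} is a collection of numbers $\varphi_{g,n}(v_1,\dots,v_n)$, $g\ge0$, $n\ge1$, symmetric in the words and invariant under rotation of each word. Given letters $j=(j_1,\dots,j_\ell)$ and $\sigma\in S_\ell$, each cycle $c$ of $\sigma$ reads a cyclic word $j_c$. Set
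\[
\varphi^\bullet_j(\sigma)\coloneqq\sum\ \prod_{\{c_1,\dots,c_n\}}\ \sum_{g\ge0}\hbar^{2g-2+n}\varphi_{g,n}(j_{c_1},\dots,j_{c_n}).
\]
The first sum is over set partitions of the cycles of $\sigma$, and the product is over their blocks.

\begin{definition}
An \emph{ordinary} system $\varphi$ and a \emph{fully simple} system $\varphi^\vee$ are \emph{dual} if
\begin{equation}\label{eq:master}
\varphi_j^\bullet(\sigma)=\sum_{\pi\in S_\ell}\hbar^{\ell-\#(\sigma\pi^{-1})}\varphi_j^{\vee\bullet}(\pi)
\end{equation}
for all $j$ and $\sigma$, where $\#$ is the number of cycles.
\end{definition}

This is the relation between joint moments and joint free cumulants \cite{CMSS,BCGLS}. For $d=1$ it is the action of the operator $\mathcal D$ of \cite{BDKS}. For independent GUE matrices with entries of variance $\hbar=1/N$, Wick's formula says that expectations of products of traces are given by \eqref{eq:master} with
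\begin{equation}\label{eq:Gauss}
\varphi^\vee_{0,1}(jj)=1\quad(1\le j\le d),\qquad\text{all other values of }\varphi^\vee\text{ equal to }0.
\end{equation}

A \emph{decorated graph} is a possibly disconnected ribbon graph with black and white vertices and $n$ labelled faces, together with a partition of the black vertices into blocks $B$ and a genus $h_B\ge0$ for each block. An isolated vertex has one face. A black vertex is \emph{simple} if it forms a block of genus $0$ on its own. We call the decorated graph \emph{connected} if it becomes connected when the vertices in each block are identified. Its genus $g$ is defined by
\begin{equation}\label{eq:genus}
2g-2+n=\#\text{edges}-\#\text{vertices}+\sum_B(2h_B-2+2|B|).
\end{equation}

\begin{lemma}\label{lem:graphs}
Consider connected bipartite decorated graphs of genus $g$ without isolated vertices, with a letter in each black corner and a marked black corner in each face, such that the $i$-th face reads $v_i$ from its marked corner. Then $\varphi_{g,n}(v_1,\dots,v_n)$ is the sum over these graphs of
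\begin{equation}\label{eq:blocks}
\prod_B\varphi^\vee_{h_B,|B|}(\text{the words read around the vertices of }B).
\end{equation}
\end{lemma}

\begin{proof}
A pair $(\sigma,\pi)$ is a bipartite ribbon graph with edges $1,\dots,\ell$. Its black vertices, white vertices and faces are the cycles of $\pi$, $\sigma\pi^{-1}$ and $\sigma$. Place $j_e$ in the black corner between $e$ and $\pi(e)$. Expanding $\varphi^{\vee\bullet}$ produces the blocks and their genera, and the total power of $\hbar$ is the right hand side of \eqref{eq:genus}. Now take the connected parts of both sides of \eqref{eq:master}.
\end{proof}

\section{Polynomials in GUE matrices}\label{sec:GUE}

\subsection{Definitions}
Let $G=(G_1,\dots,G_d)$ be independent $N\times N$ GUE matrices with entries of variance $1/N$. Their limit is the free semicircular family $s=(s_1,\dots,s_d)$. It acts on the Fock space with orthonormal basis $e_v$ indexed by all words, including $\Omega=e_\emptyset$. Namely, $s_j=l_j+l_j^*$ with $l_je_v=e_{jv}$. The state $\tau=\langle\Omega,\,\cdot\,\Omega\rangle$ is a faithful trace on the $C^*$-algebra generated by $s$.

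Let $p\in\Mat_D\otimes\,\C\langle x_1,\dots,x_d\rangle$ be a polynomial in noncommuting self-adjoint variables with $D\times D$ matrix coefficients. If $p=p^*$, we denote by $\mu$ the spectral measure of $p(s)$ for $\tr\otimes\,\tau$. Matrix traces are not normalised, so $\mu$ has mass $D$. Its support $\Sigma$ is the spectrum of $p(s)$.

\subsection{The rate of strong convergence}
Haagerup and Thorbj\o rnsen \cite{HT} proved that $\|p(G)\|\to\|p(s)\|$. Parraud \cite{Par} confined the eigenvalues to within $N^{-1/2+o(1)}$ of $\Sigma$. Chen, Garza-Vargas and van Handel \cite{CGvH} obtained a tail bound with exponent $N\delta^2$, which also allows very large $D$. The rate $N^{-2/3+o(1)}$ was proved for scalar quadratic polynomials, in Wigner matrices, by Fronk, Kr\"uger and Nemish \cite{FKN}.

\begin{theorem}\label{th:rate}
For all $D,d,q$ there is $c>0$ such that every nonzero $p$ of degree at most $q$ satisfies
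\begin{equation}\label{eq:tail}
\mathbb P\big(\|p(G)\|\ge(1+\delta)\|p(s)\|\big)\le3DN\,e^{-cN\delta^{3/2}},\qquad N\ge1,\quad 0<\delta\le1 .
\end{equation}
Moreover, $N^{2/3-\epsilon}\big(\|p(G)\|-\|p(s)\|\big)\to0$ in probability for every $\epsilon>0$.
\end{theorem}

The exponents $3/2$ and $2/3$ are optimal already for $p=x_1$. The two statements are proved in Sections~\ref{sec:tail} and~\ref{sec:lower}.

\subsection{Edge universality}
Let $\Ai_1>\Ai_2>\cdots$ be the Airy point process, the limit of $N^{2/3}(\lambda_j-2)$ for the eigenvalues of one GUE matrix. The law of $\Ai_1$ is the Tracy--Widom law \cite{TW}. The same limit is known for particular models, such as products of Ginibre matrices \cite{LWZ} and correlated matrices with a uniformly nondegenerate covariance \cite{AEKS}.

Let $p=p^*$. A point $E\in\Sigma$ is a \emph{right edge} if $(E,E+\delta_0]\cap\Sigma=\emptyset$ for some $\delta_0>0$. We call it \emph{regular} if $\mu([E-\delta,E])=O(\delta^{3/2})$ as $\delta\to0$. Left edges are treated by changing the sign of $p$.

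\begin{theorem}\label{th:Airy}
Let $E$ be a regular right edge of a self-adjoint polynomial $p$. There is a finite nonempty array of numbers $\gamma_{ia}>0$, $1\le i\le I$, $1\le a\le k_i$, with the following properties. The density of $\mu$ is asymptotic to $\pi^{-1}\sum_{i,a}\gamma_{ia}^{-3/2}\sqrt{E-x}$ as $x\uparrow E$. If $\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues of $p(G)$ below $E+\delta_0$, then for every $M$ the vector $\big(N^{2/3}(\lambda_j-E)\big)_{j\le M}$ converges in law to the $M$ largest points of the multiset
\[
\Xi\coloneqq\big\{\gamma_{ia}\,\Ai^{(i)}_j:\ 1\le i\le I,\ 1\le a\le k_i,\ j\ge1\big\},
\]
where $\Ai^{(1)},\dots,\Ai^{(I)}$ are independent Airy processes.
\end{theorem}

Unions cannot be avoided. The polynomial $x_1^2$ gives two independent Airy processes, and $\diag(x_1-2,\,2x_1-4)$ gives two rescaled copies of the same one. The $\gamma_{ia}$ are computed by finite-dimensional linear algebra in Lemma~\ref{lem:algebra}, which also gives a criterion for a single Airy process. For scalar quadratic polynomials the edges are regular outside an explicit list of exceptions \cite{FKN}. In degree one we get the following.

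\begin{corollary}\label{cor:pencil}
Let $a_0,\dots,a_d$ be Hermitian matrices. Assume that $a_1,\dots,a_d$ are not all zero and are not simultaneously congruent to a nontrivial direct sum. Then the largest eigenvalue of $a_0\otimes1+\sum_ja_j\otimes G_j$ has Tracy--Widom fluctuations of order $N^{-2/3}$.
\end{corollary}

Both statements are proved in Section~\ref{sec:edge}.

\section{Duality}\label{sec:duality}

\subsection{Objects}
Let $\varphi$ and $\varphi^\vee$ be any dual systems. Fix $k\ge1$, and let $X^1,\dots,X^n$ be $d$-tuples of $k\times k$ matrices with indeterminate entries. The ordinary $n$-point functions are the formal series
\[
\Mf_{g,n}(X^1,\dots,X^n)\coloneqq\sum_{v_1,\dots,v_n}\varphi_{g,n}(v_1,\dots,v_n)\prod_{f=1}^n\frac{\tr X^f_{v_f}}{|v_f|}.
\]
The fully simple functions $\Mf^\vee_{g,n}$ are defined in the same way from $\varphi^\vee$. Taken for all $k$, these series determine the correlators. To a tuple $X$ we associate a tuple $A$ by
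\begin{equation}\label{eq:change}
A_j\coloneqq(1+y)X_j,\qquad y\coloneqq\sum_v\varphi_{0,1}(v)X_v .
\end{equation}
This is the noncommutative form of the change of variables $w=X(1+y)$ of \cite{BDKS}. For two tuples set
\[
T(A,A')\coloneqq\sum_{v,v'}\varphi^\vee_{0,1}(vv')\,A_v\otimes A'_{v'}\in\Mat_k\otimes\Mat_k^{\rm op}.
\]
We identify this algebra with $\operatorname{End}(\Mat_k)$ by letting $U\otimes U'$ act as $Y\mapsto UYU'$.

\subsection{Duality formulation}
A \emph{scheme} is a connected decorated graph, not necessarily bipartite, in which all white vertices and all simple black vertices have valency at least $3$. Let $\Gamma_{g,n}$ be the set of schemes of genus $g$ with $n$ faces. Equation \eqref{eq:genus} can be written as
\begin{equation}\label{eq:finite}
2g-2+n=\sum_{\text{white }u}\big(\tfrac12\operatorname{val}u-1\big)+\sum_B\big(2h_B-2+|B|+\tfrac12\operatorname{val}B\big),
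\end{equation}
where $\operatorname{val}B$ is the total valency of $B$. If a scheme has an edge, every summand is at least $1/2$. So $\Gamma_{g,n}$ is finite.

The weight $\wgt(\Gamma)$ of a scheme is the following function of $A^1,\dots,A^n$.
\begin{itemize}
\item Put a word $v$ in each black corner. If the corner lies in the face $f$, it carries the matrix $A^f_v$. An isolated black vertex gets one word $v$ and carries $A^f_v/|v|$.
\item To an edge between faces $f$ and $f'$ assign $T(1-T)^{-1}$ if both its ends are white, and $(1-T)^{-1}$ otherwise. Here $T=T(A^f,A^{f'})$, and the two tensor factors are carried by the two sides of the edge.
\item Multiply the matrices around each face and take the trace. Multiply these traces together and by \eqref{eq:blocks}, and sum over the words.
\end{itemize}

\begin{theorem}\label{th:duality}
We have $y=\sum_v\varphi^\vee_{0,1}(v)A_v$. For $(g,n)\ne(0,1)$, with $A^f$ related to $X^f$ by \eqref{eq:change},
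\begin{equation}\label{eq:duality}
\Mf_{g,n}(X^1,\dots,X^n)=\sum_{\Gamma\in\Gamma_{g,n}}\frac{\wgt(\Gamma)}{|\Aut\Gamma|}-\delta_{g,0}\delta_{n,2}\log\det\big(1-T(A^1,A^2)\big).
\end{equation}
\end{theorem}

\begin{remark}
The sums over words are derivatives of the functions $\Mf^\vee_{h,m}$. For a black vertex with corners in faces $f_1,\dots,f_r$, substitute the tuple $\diag(A^{f_1},\dots,A^{f_r})(1+Y)$ in the corresponding argument, where $Y$ has blocks $Y_i$ in positions $(i,i+1)$ modulo $r$. Then take the part linear in each $Y_i$. So \eqref{eq:duality} is a finite closed expression in the fully simple functions. The scheme without edges contributes $\Mf^\vee_{g,n}(A^1,\dots,A^n)$. By \eqref{eq:finite} all other terms involve only $\Mf^\vee_{h,m}$ with $2h+m<2g+n$, so the relation can be inverted recursively.
\end{remark}

\subsection{Special cases and examples}
The formula for $y$ is the multivariable $R$-transform relation \cite[Lecture 16]{NS}. For $(g,n)=(0,2)$ we get
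\[
\Mf_{0,2}(X^1,X^2)=\Mf^\vee_{0,2}(A^1,A^2)-\log\det\big(1-T(A^1,A^2)\big).
\]
For $d=k=1$ one has $1-T=(1/X^1-1/X^2)/(1/A^1-1/A^2)$, and this is the second order relation of \cite{CMSS}. For block Gaussian matrices the covariance was computed in \cite{DMB}.

For one GUE matrix and $(g,n)=(1,1)$ two schemes contribute. With $k=1$, $A=X(1+A^2)$ and $t=A^2/(1-A^2)$ we obtain
\[
\Mf_{1,1}=\frac{t^2}4+\frac{t^3}6=\frac{X^4}4+10\,\frac{X^6}6+\cdots,
\]
in agreement with the numbers $1$ and $10$ of genus one gluings of a square and a hexagon.

\subsection{Duality proof}
\begin{proof}[Proof of Theorem~\ref{th:duality}]
The factors $1/|v_f|$ remove the marked corners in Lemma~\ref{lem:graphs}. Thus $\Mf_{g,n}$ is a sum over unmarked graphs counted with $1/|\Aut|$, in which a letter $j$ in the face $f$ stands for $X_j^f$ and a trace is taken around each face.

\emph{Trees.} The graphs with $(g,n)=(0,1)$ are the plane trees whose black vertices are all simple. Hence $1+y$ is the sum over such trees rooted in a white corner, including the one-vertex tree, with the matrices multiplied along the contour. Cut the last edge at the root. It leads to a black vertex with a word $j_1\dots j_\ell$, whose other $\ell-1$ edges lead to roots of trees of the same kind. Therefore
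\[
y=\sum\varphi^\vee_{0,1}(j_1\dots j_\ell)\,(1+y)X_{j_1}\cdots(1+y)X_{j_\ell}.
\]

\emph{Pruning.} Let $(g,n)\ne(0,1)$. Repeatedly delete white leaves and simple black leaves. Every component of the ribbon graph contains a cycle or a non-simple black vertex, so the result does not depend on the order of deletions. We call it the core. It has the same $g$ and $n$, and its white and simple black vertices have valency at least $2$.

The graphs with a given core arise by grafting trees into its corners. A white corner contributes $1+y$. A black corner is subdivided by edges leading to white roots, and contributes $X_{j_1}(1+y)\cdots(1+y)X_{j_\ell}$ for some word $v=j_1\dots j_\ell$. White and black corners alternate along a face, so a black corner together with the preceding white one gives $A_v$. Around an isolated black vertex the letters are only cyclically ordered, which gives $\tr A_v/|v|$.

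\emph{Chains.} A bivalent simple black vertex of the core now contributes $T(A^f,A^{f'})$. The two faces run along a chain in opposite directions, so a chain with $\ell$ such vertices contributes $T^\ell$ in $\Mat_k\otimes\Mat_k^{\rm op}$. If a component of the core consists only of bivalent white and bivalent simple black vertices, then it is the whole core and $(g,n)=(0,2)$. These cycles give $\sum_{\ell\ge1}\tr(T^\ell)/\ell=-\log\det(1-T)$.

In all other cases, erasing these bivalent vertices leaves a scheme. Since the core is bipartite, an edge of the scheme comes from a chain with any $\ell\ge1$ if both its ends are white, and with any $\ell\ge0$ otherwise. Summing over $\ell$ gives \eqref{eq:duality}. Both reductions commute with isomorphisms, so they respect the factors $1/|\Aut|$.
\end{proof}

\section{Proof of the tail bound}\label{sec:rate}

Until Section~\ref{sec:tail} we assume that $p=p^*$ has degree at most $q$, where $q\ge1$, and that $\Sigma\subset[0,1]$. Put $P=p(G)$. By Wick's formula the joint cumulant of $\Tr P^{\ell_1},\dots,\Tr P^{\ell_n}$ is a finite sum
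\begin{equation}\label{eq:cumulant}
\sum_{g\ge0}N^{2-2g-n}c_{g,n}(\ell_1,\dots,\ell_n),\qquad c_{0,1}(\ell)=\int x^\ell\,d\mu .
\end{equation}
Set $F_{g,n}(z_1,\dots,z_n)\coloneqq\sum_{\ell_1,\dots,\ell_n\ge1}c_{g,n}(\ell_1,\dots,\ell_n)\prod_fz_f^{-\ell_f}/\ell_f$.

\subsection{Linearisation}
Following \cite{And}, choose Hermitian $k\times k$ matrices $a_0,\dots,a_d$ such that, with $J=\diag(1_D,0)$,
\[
L(z,x)\coloneqq zJ-a_0-\sum_ja_jx_j=\begin{pmatrix}z-p_0(x)&-u(x)^*\\-u(x)&Q(x)\end{pmatrix},
\]
where $Q^{-1}$ is a polynomial and $p=p_0+u^*Q^{-1}u$. This is possible with $k$ bounded in terms of $D,d,q$. Indeed, a monomial is the corner entry of $(1-Z)^{-1}$, where $Z$ has its letters on the superdiagonal. Taking direct sums, write $p/2=u_1(1-Z)^{-1}u_2$ with $u_1,u_2$ constant and $Z$ linear and strictly triangular. Then take $p_0=0$, $u=\binom{u_1^*}{u_2}$ and $Q=\left(\begin{smallmatrix}0&1-Z^*\\1-Z&0\end{smallmatrix}\right)$.

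The Schur complement formula gives
\begin{equation}\label{eq:Schur}
L^{-1}=\diag(0,Q^{-1})+V(z-p)^{-1}V^*,\qquad V=\tbinom{1}{Q^{-1}u}.
\end{equation}
It also gives $\det L(z,G)=\mathrm{const}\cdot\det(z-P)$, because $\det Q(G)$ is a polynomial without complex zeros. Define
\[
m(z)\coloneqq(\mathrm{id}\otimes\tau)\,L(z,s)^{-1},\qquad A_j(z)\coloneqq m(z)a_j,\qquad T_{z,z'}(Y)\coloneqq\sum_jA_j(z)YA_j(z').
\]
These are holomorphic outside $\Sigma$, including at infinity. The Cauchy transform of $\mu$ is $W(z)\coloneqq\tr(Jm(z))$.

\begin{lemma}\label{lem:formula}
The matrix $m(z)$ is invertible for $z\in\C\setminus\Sigma$, and
\begin{equation}\label{eq:Dyson}
m(z)^{-1}+\sum_ja_jm(z)a_j=zJ-a_0 .
\end{equation}
As series in the $1/z_f$ we have $F_{0,2}=-\log\det(1-T_{z_1,z_2})$ and, for $2g-2+n>0$,
\begin{equation}\label{eq:F}
F_{g,n}=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_{(v_e)}\prod_{f=1}^n\tr A_{v(f)}(z_f).
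\end{equation}
Here $\Gamma$ runs over connected ribbon graphs of genus $g$ with $n$ labelled faces and all valencies at least $3$. Each edge $e$ carries a word $v_e$ on one side and $\bar v_e$ on the other, and $v(f)$ is the word read around $f$.
\end{lemma}

\begin{proof}
Put $b=zJ-a_0$ and $X_j=b^{-1}a_j$. By \eqref{eq:Schur} at $x=0$, $X_j$ is a power series in $1/z$. The coefficient of $x_v$ in $L(z,x)^{-1}$ is $X_vb^{-1}$. So by \eqref{eq:Schur} the order of $X_v$ in $1/z$ tends to infinity with $|v|$, and we may substitute $X$ in Theorem~\ref{th:duality}.

We get $1+y=mb$, so the tuple \eqref{eq:change} is $A(z)$. By \eqref{eq:Gauss}, $y=\sum_jA_j^2$. This is \eqref{eq:Dyson} near infinity, and hence everywhere by analytic continuation. Next,
\[
\sum_v\frac{\tr X_v\,\Tr G_v}{|v|}=-\log\frac{\det L(z,G)}{(\det b)^N}=\sum_{\ell\ge1}\frac{\Tr P^\ell-N\tr p(0)^\ell}{\ell z^\ell}.
\]
Taking cumulants shows that $F_{g,n}=\Mf_{g,n}(X(z_1),\dots,X(z_n))$ for $(g,n)\ne(0,1)$. By \eqref{eq:Gauss}, schemes with a black vertex have weight zero, and $T^\ell=\sum_{|v|=\ell}A_v\otimes A'_{\bar v}$.
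\end{proof}

\subsection{Decay in the fully simple variables}
For $z\notin[0,1]$ define $\xi=\xi(z)$ by $2z-1=(\xi+\xi^{-1})/2$ and $|\xi|>1$. Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. The next estimate uses polynomial approximation in the way that \cite{DMS} does for band matrices.

\begin{lemma}\label{lem:decay}
For $z\in\C\setminus[0,1]$ we have
\begin{equation}\label{eq:Fock}
L(z,s)^{-1}\Omega=\sum_{|v|\ge0}A_v(z)m(z)\otimes e_v,
\end{equation}
and there is a constant $C_z$ such that $\sum_{|v|=\ell}\|A_v(z)\|_2^2\le C_z|\xi(z)|^{-2\ell/q}$ for all $\ell$.
\end{lemma}

\begin{proof}
For words of a fixed large length, $A_v(z)=O(1/z)$. So the series $\psi$ on the right of \eqref{eq:Fock} converges for large $z$. The coefficient of $e_v$ in $\sum_j(a_j\otimes s_j)\psi$ is $(m^{-1}+\sum_ja_jma_j)A_vm$ for $v\ne\emptyset$, and $\sum_ja_jma_jm$ for $v=\emptyset$. By \eqref{eq:Dyson}, $L(z,s)\psi=1\otimes\Omega$. This proves \eqref{eq:Fock} for large $z$. It extends to all $z\notin[0,1]$ coefficient by coefficient.

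The expansion of $(z-x)^{-1}$ in the Chebyshev polynomials of $[0,1]$ has $r$-th coefficient $O(|\xi|^{-r})$, and these polynomials are bounded by $1$ on $\Sigma$. Insert it in \eqref{eq:Schur}. The $r$-th term is a polynomial in $s$ of degree at most $qr+\mathrm{const}$ and of norm $O(|\xi|^{-r})$. It sends $\Omega$ to a combination of words of at most that length. So the length $\ell$ component of \eqref{eq:Fock} has norm $O(|\xi|^{-\ell/q})$. Finally, $m(z)$ is invertible.
\end{proof}

By the Cauchy--Schwarz inequality, the spectral radius of $T_{z,z'}$ is at most $|\xi(z)\xi(z')|^{-1/q}<1$. Hence the formulas of Lemma~\ref{lem:formula} continue $F_{g,n}$ holomorphically to $(\C P^1\setminus[0,1])^n$.

We have no control of $C_z$ near the spectrum. However, \eqref{eq:F} involves only traces, and this allows us to remove the constant.

\begin{lemma}\label{lem:graphbound}
Let $\chi=2g-2+n>0$ and $\max_f|\xi(z_f)|^{-1/q}\le\theta<1$. Then
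\[
|F_{g,n}(z_1,\dots,z_n)|\le(C\chi)^\chi(1-\theta)^{-3\chi},
\]
where $C$ depends only on $n$ and $k$.
\end{lemma}

\begin{proof}
By continuity we may assume that the first inequality for $\theta$ is strict. For each $f$ the matrix $S=\sum_{|v|\ge0}\theta^{-2|v|}A_v(z_f)A_v(z_f)^*$ is then finite and positive definite, and $\sum_jA_jSA_j^*\le\theta^2S$. Replacing $A_j(z_f)$ by $S^{-1/2}A_j(z_f)S^{1/2}$ does not change \eqref{eq:F}. After this replacement $\sum_jA_jA_j^*\le\theta^2$, and so
\[
\sum_{|v|=\ell}\|A_v(z_f)\|_2^2\le k\theta^{2\ell}.
\]
Bound the trace around a face by $\sqrt k$ times the product of the Hilbert--Schmidt norms of the matrices on its edge sides. The sum over words now factorises over the edges. By Cauchy--Schwarz each edge gives at most $k\sum_{\ell\ge1}\theta^{2\ell}\le k/(1-\theta)$.

Each graph has at most $3\chi$ edges. Cutting the $\chi+1$ edges outside a spanning tree leaves a plane tree with at most $4\chi+1$ edges and a pairing of $2\chi+2$ of its leaves. So there are at most $n!\,C_0^\chi(2\chi+1)!!$ graphs, with an absolute constant $C_0$.
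\end{proof}

\subsection{High traces}
Let $\cC$ be the boundary of the triangle with vertices $1$ and $(-1\pm i)/2$. For $0<\eta\le1$ put $\cC_\eta=(1+\eta)\cC$. There are absolute constants such that
\begin{equation}\label{eq:contour}
\log|\xi(z)|\ge c\sqrt\eta\quad\text{on }\cC_\eta,\qquad\int_{\cC_\eta}\ell|z|^{\ell-1}|dz|\le C(1+\eta)^\ell .
\end{equation}
For the first bound, note that $\log|\xi(z)|\asymp|z-1|^{1/2}$ near $1$ as long as $\arg(z-1)$ stays away from $\pm\pi$. The second follows from $|z|\le e^{-c|z-1|}$ on $\cC$. We have
\begin{equation}\label{eq:Cauchy}
c_{g,n}(\ell_1,\dots,\ell_n)=\oint_{\cC_\eta^n}F_{g,n}(z_1,\dots,z_n)\prod_{f=1}^n\frac{\ell_fz_f^{\ell_f-1}dz_f}{2\pi i}.
\end{equation}

\begin{proposition}\label{prop:moments}
Let $\chi=2g-2+n>0$ and $\ell=\ell_1+\dots+\ell_n$. Then
\[
|c_{g,n}(\ell_1,\dots,\ell_n)|\le\big(C\ell^{3/2}/\sqrt\chi\big)^\chi,
\]
where $C$ depends only on $n,k,q$.
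\end{proposition}

\begin{proof}
A Wick pairing has at most $q\ell/2$ pairs, so $c_{g,n}=0$ unless $\chi\le q\ell$. Take $\eta=\chi/(q\ell)$ in \eqref{eq:Cauchy}. Lemma~\ref{lem:graphbound} and \eqref{eq:contour} give the bound $(C\chi)^\chi\eta^{-3\chi/2}e^\chi$.
\end{proof}

\subsection{The tail bound}\label{sec:tail}
\begin{proof}[Proof of \eqref{eq:tail}]
Apply the above to $p^*p/\|p(s)\|^2$, so that $P\ge0$. Since $(x/\sqrt\chi)^\chi\le2^{-\chi}e^{2x^2}$, Proposition~\ref{prop:moments} gives
\begin{equation}\label{eq:mean}
\Big|\mathbb E\Tr P^\ell-N\int x^\ell d\mu\Big|\le e^{C\ell^3/N^2},
\end{equation}
with $C$ depending only on $D,d,q$. By Markov's inequality,
\[
\mathbb P(\|P\|\ge1+\delta)\le2DN\exp\big(-\ell\delta/2+C\ell^3/N^2\big)
\]
for every integer $\ell\ge0$. For $\ell=\lfloor N\sqrt{\delta/(4C)}\rfloor$ the right hand side is at most $2DNe^{-\ell\delta/4}$. This gives \eqref{eq:tail} with $c=1/(8\sqrt C)$.
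\end{proof}

\begin{remark}\label{rem:gaps}
Let $p=p^*$ and let $(\alpha,\alpha')$ be a bounded gap of $\Sigma$. Applying \eqref{eq:tail} to $1+\epsilon(p-\alpha)(\alpha'-p)$ with small $\epsilon>0$ gives a bound of the same form for the probability of an eigenvalue in $[\alpha+\delta,\alpha'-\delta]$. For the unbounded gaps use $\mathrm{const}\pm p$. In particular, with probability tending to $1$ all eigenvalues lie within $o(1)$ of $\Sigma$.
\end{remark}

\section{Proof of edge universality}\label{sec:edge}

Write a variation of $m$ as $(1+\Delta)m$. Up to an invertible factor, the derivative of \eqref{eq:Dyson} in $\Delta$ is $T_{z,z}-1$, which is invertible. So $m(z)$ is an isolated solution of a polynomial system, and it is an algebraic function of $z$. This holds without any regularity assumption.

It suffices to prove Theorem~\ref{th:Airy} when $\Sigma\subset[0,1]$ and $E=1$. Indeed, for small $\epsilon>0$ the polynomial $f(x)=1+\epsilon(x-E)(E+\delta_0-x)$ satisfies $f(E)=1$, $f'(E)>0$, and $0\le f<1$ on $\Sigma\setminus\{E\}$. Then $1$ is a regular edge of $f(p)$, and by Remark~\ref{rem:gaps} the theorem for $f(p)$ implies it for $p$. If $E=\max\Sigma$ one can take $f$ affine, which changes $A(E)$ only by conjugation. We assume this normalisation and the regularity of the edge until the end of Section~\ref{sec:process}.

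\subsection{Critical modes}
Regularity gives $\int|z-x|^{-2}d\mu(x)=O(|z-1|^{-1/2})$ as $z\to1$ with $\arg(z-1)$ away from $\pm\pi$. By \eqref{eq:Schur} and H\"older's inequality for $\tr\otimes\,\tau$, the same bound holds for $\|m'(z)\|$ and for the squared norm of \eqref{eq:Fock}. Also, for real $z>1$ the matrix $m(z)$ is Hermitian and $m'(z)\le0$. Hence the Puiseux expansion of $m(z)$ has the form
\begin{equation}\label{eq:Puiseux}
m(z)=\big(1-R\sqrt{z-1}+o(\sqrt{z-1})\big)\,m,\qquad m=m^*,\quad Rm\ge0 .
\end{equation}
From now on $m$, $A_j$ and $T$ without arguments denote the values at $1$. The matrix $m$ is invertible by \eqref{eq:Dyson}. From \eqref{eq:Fock} and Cauchy--Schwarz we obtain, in the same sectors,
\begin{equation}\label{eq:stability}
\|(1-T_{z,z'})^{-1}\|\le\sum_{|v|\ge0}\|A_v(z)\|_2\|A_{\bar v}(z')\|_2=O\big(|z-1|^{-1/4}|z'-1|^{-1/4}\big).
\end{equation}

Let $\cN\coloneqq\ker(1-T)\subset\Mat_k$. The operator $T$ is symmetric for the bilinear form $\tr(YY')$, so the image of $1-T$ is $\cN^\perp$.

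\begin{lemma}\label{lem:modes}
We have $\cN\ne0$, $R\in\cN$, and
\begin{equation}\label{eq:second}
\tr(YR^2)=\tr(YmJ)\qquad\text{for }Y\in\cN.
\end{equation}
For $\operatorname{Re}\zeta,\operatorname{Re}\zeta'>0$ the form
\[
\beta_{\zeta,\zeta'}(Y,Y')\coloneqq\tr\big((\zeta RY+\zeta'YR)Y'\big)
\]
is nondegenerate on $\cN$. If $z=1+\epsilon^2\zeta^2$, $z'=1+\epsilon^2\zeta'^2$ and $\epsilon\downarrow0$, then $\epsilon(1-T_{z,z'})^{-1}Z$ tends to the element $Y\in\cN$ defined by $\beta_{\zeta,\zeta'}(Y,Y')=\tr(ZY')$ for all $Y'\in\cN$.
\end{lemma}

\begin{proof}
If $\cN=0$, the implicit function theorem makes $m(z)$ holomorphic at $1$, contradicting $1\in\Sigma$. With $m(z)=(1+\Delta)m$, equation \eqref{eq:Dyson} becomes
\[
(T-1)\Delta+\Delta^2+O(\Delta^3)=(z-1)mJ .
\]
The leading order gives $R\in\cN$. Pairing with $Y\in\cN$ kills the first term and gives \eqref{eq:second}.

By \eqref{eq:Puiseux}, $1-T_{z,z'}=1-T+\epsilon H+o(\epsilon)$, where $H(Y)=\zeta R\,T(Y)+\zeta'T(YR)$. On $\cN$ we have $\tr(H(Y)Y')=\beta_{\zeta,\zeta'}(Y,Y')$. If this form were degenerate, we would have $H(Y)=(1-T)Z$ for some nonzero $Y\in\cN$. Then $(1-T_{z,z'})(Y-\epsilon Z)=o(\epsilon)$, contradicting \eqref{eq:stability}.

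Finally, $Y_\epsilon=\epsilon(1-T_{z,z'})^{-1}Z$ is bounded by \eqref{eq:stability}, and its limit points lie in $\cN$. Pairing $(1-T_{z,z'})Y_\epsilon=\epsilon Z$ with $Y'\in\cN$ identifies them.
\end{proof}

\begin{lemma}\label{lem:algebra}
There is a linear isomorphism $\cN\to\bigoplus_{i=1}^I\Mat_{k_i}$, $Y\mapsto(y_i)$, such that
\[
\tr(YY'Y'')=\sum_i\tr(y_iy_i'y_i''),
\]
and such that the components $r_i$ of $R$ have positive eigenvalues $r_{i1},\dots,r_{ik_i}$. If $A_1,\dots,A_d$ have no nontrivial common invariant subspace, then $\dim\cN=1$.
\end{lemma}

\begin{proof}
\emph{Step 1: the eigenvalue $1$ is semisimple.} Since $A_j^*=a_jm$, the map $Y\mapsto Ym$ conjugates $T$ to the positive map $\cT(S)=\sum_jA_jSA_j^*$. Its spectral radius is at most $1$, by continuity from $z>1$. Let $\nu\ge1$ be the order of the pole of $(1-t\cT)^{-1}$ at $t=1$, and put
\[
\Pi\coloneqq\lim_{t\uparrow1}(1-t)^\nu(1-t\cT)^{-1}.
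\]
This is a nonzero positive map with image in $\ker(1-\cT)$. So $S_0\coloneqq\Pi(1)$ is a nonzero positive semidefinite fixed point, and $Y_0\coloneqq S_0m^{-1}\in\cN$.

If $\nu\ge2$, then $Y_0$ also lies in the image of $1-T$. Hence
\[
0=\tr(Y_0R)=\|S_0^{1/2}m^{-1}(Rm)^{1/2}\|_2^2 .
\]
This forces $Y_0R=RY_0=0$, contradicting the nondegeneracy of $\beta$. So $\nu=1$, the map $\Pi$ is a projection onto $\ker(1-\cT)$, and $\tr(YY')$ is nondegenerate on $\cN$.

\emph{Step 2: reduction to a unital map.} Write $S_0=\iota\iota^*$ with $\iota$ injective. From $\cT(S_0)=S_0$ we get $A_j\iota=\iota B_j$ for matrices $B_j$ with $\sum_jB_jB_j^*=1$. A Hermitian fixed point $S$ of $\cT$ satisfies $\pm S=\pm\Pi(S)\le\|S\|S_0$. Hence $\cN$ consists of the matrices $Y=\iota x\iota^*m^{-1}$ with $x$ fixed by $\Phi(x)=\sum_jB_jxB_j^*$. The Hermitian matrix $h=\iota^*m^{-1}\iota$ satisfies $hB_j=\iota^*a_j\iota$. Thus
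\begin{equation}\label{eq:h}
\sum_jB_jB_j^*=1,\qquad hB_j=B_j^*h,\qquad\tr(Y_1\cdots Y_r)=\tr(x_1h\cdots x_rh).
\end{equation}

The kernel of $h$ is invariant under the $B_j$. So compression to $(\ker h)^\perp$ preserves \eqref{eq:h} and intertwines $\Phi$ with the map defined by the compressed $B_j$. On fixed points this compression is injective, since $\tr(YY')$ is nondegenerate. It is also surjective: extend a fixed point by zero and take the Ces\`aro limit of its iterates under the unital map $\Phi$. This lift preserves positivity. We may therefore assume that $h$ is invertible. The condition $x\ge0$ still corresponds to $Ym\ge0$.

\emph{Step 3: the fixed points form an algebra.} This step is standard, see \cite{Lin}. By \eqref{eq:h}, $\sum_jB_j^*h^2B_j=h^2$. If $x$ is fixed, then so is $x^*$, and
\[
\sum_j[x,B_j][x,B_j]^*=\Phi(xx^*)-xx^* .
\]
The right hand side has zero trace against $h^2>0$, so $x$ commutes with every $B_j$. The converse is clear. Hence the fixed points form a $*$-algebra $\cA\cong\bigoplus_i\Mat_{k_i}$, the commutant of the $B_j$. If the $A_j$ have no nontrivial common invariant subspace, then $\iota$ is invertible and $\cA=\C$.

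\emph{Step 4: the cubic form.} An element $x\in\cA$ commutes with $B_j^*$, so $h^{-1}xh$ commutes with $h^{-1}B_j^*h=B_j$. Thus $h$ normalises $\cA$ and induces a permutation $\varpi$ of its minimal central projections $e_i$. The trace $\tr(e_ihx_2h\cdots x_rh)$ vanishes unless $\varpi^r(i)=i$. Nondegeneracy of $\tr(YY')$ gives $\varpi^2=\mathrm{id}$, and nondegeneracy of $\beta$ gives $\varpi^3=\mathrm{id}$. So $\varpi=\mathrm{id}$, and $h$ acts on $\cA$ by an inner automorphism.

Write $h=h_0h_1$, where $h_0\in\cA$ is invertible and $h_1$ commutes with $\cA$. Let $(y_i)$ be the components of $xh_0$. The functional $\tr(\,\cdot\,h_1^3)$ is a trace on $\cA$, so
\[
\tr(YY'Y'')=\sum_ic_i\tr(y_iy_i'y_i'')\qquad\text{for some }c_i\in\C.
\]

\emph{Step 5: signs.} Nondegeneracy of $\beta_{\zeta,\zeta'}$ means that $c_i\ne0$ and $\zeta r_{ia}+\zeta'r_{ib}\ne0$. As $\zeta'/\zeta$ ranges over $\C\setminus(-\infty,0]$, the $r_{ia}$ are nonzero and all ratios $r_{ia}/r_{ib}$ are positive. Let $x\ge0$ correspond to $R$, and let $Y$ correspond to $e_ix\ge0$. Then $Ym\ge0$, and \eqref{eq:second} gives
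\[
c_i\tr r_i^3=\tr(YR^2)=\tr(YmJ)\ge0 .
\]
Therefore $c_ir_{ia}^3>0$ for all $a$. Multiplying $y_i$ by a suitable cube root of $c_i$ makes $c_i=1$ and $r_{ia}>0$.
\end{proof}

Define $\gamma_{ia}\coloneqq r_{ia}^{-2}$. Equations \eqref{eq:Puiseux} and \eqref{eq:second} with $Y=R$ give
\begin{equation}\label{eq:W}
W(z)=W(1)-\sqrt{z-1}\,\sum_{i,a}r_{ia}^3+o(\sqrt{z-1}).
\end{equation}
This Puiseux expansion holds up to the cut, so it proves the statement about the density in Theorem~\ref{th:Airy}.

\subsection{The scaling limit}
For $2g-2+n>0$ consider Kontsevich's sum \cite{Kon} over connected trivalent ribbon graphs of genus $g$ with $n$ labelled faces,
\[
K_{g,n}(\zeta_1,\dots,\zeta_n)\coloneqq\sum_\Gamma\frac1{|\Aut\Gamma|}\prod_{e}\frac1{\zeta_{f(e)}+\zeta_{f'(e)}},
\]
where $f(e)$ and $f'(e)$ are the faces on the two sides of $e$. Put $K_{0,2}=-\log(\zeta_1+\zeta_2)$.

\begin{proposition}\label{prop:limit}
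Let $z_f=1+\epsilon^2\zeta_f^2$ with $\operatorname{Re}\zeta_f>0$, and let $\chi=2g-2+n>0$. Then
\[
\lim_{\epsilon\downarrow0}\epsilon^{3\chi}F_{g,n}(z_1,\dots,z_n)=\sum_{i=1}^I\ \sum_{b_1,\dots,b_n=1}^{k_i}K_{g,n}(r_{ib_1}\zeta_1,\dots,r_{ib_n}\zeta_n).
\]
For $(g,n)=(0,2)$ the same holds with $F_{0,2}$ and $K_{0,2}(r_{ib_1}\zeta_1,r_{ib_2}\zeta_2)$ replaced by their derivatives in $\zeta_1$.
\end{proposition}

\begin{proof}
An edge in \eqref{eq:F} carries the operator $(1-T_{z,z'})^{-1}-1$. Write it as $\sum_\alpha Y_\alpha\tr(Y'_\alpha\,\cdot\,)$. In matrix indices this means
\[
\sum_vA_v(z)_{ab}\,A_{\bar v}(z')_{a'b'}=\sum_\alpha(Y_\alpha)_{ab'}(Y'_\alpha)_{a'b}.
\]
The indices $a,b'$ belong to the two corners at one end of the edge, and $a',b$ to those at the other end. So the weight of a graph is obtained by placing $Y_\alpha$ and $Y'_\alpha$ at the ends of each edge, and taking at each vertex the trace of the adjacent matrices in cyclic order.

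Each edge is $O(1/\epsilon)$, so only graphs with $3\chi$ edges survive. These are the trivalent ones. By Lemma~\ref{lem:modes}, in the limit all matrices lie in $\cN$ and an edge carries the inverse of $\beta$. By Lemma~\ref{lem:algebra} we obtain the Feynman rules on $\bigoplus_i\Mat_{k_i}$ with vertex $\tr(yy'y'')$ and quadratic form $\tr((\zeta r_iy+\zeta'yr_i)y')$.

A connected graph uses one summand $i$. If $r_i$ is diagonal, each face carries one matrix index, and an edge contributes $1/(r_{ib}\zeta+r_{ib'}\zeta')$. General $r_i$ follow by conjugation and continuity.

For $(0,2)$ we have $\partial_{\zeta_1}F_{0,2}=\tr\big((1-T_{z_1,z_2})^{-1}\partial_{\zeta_1}T_{z_1,z_2}\big)$. The expansion \eqref{eq:Puiseux} can be differentiated, so $\epsilon^{-1}\partial_{\zeta_1}T_{z_1,z_2}\to-R\,T(\cdot)$. The limit is therefore $-\sum_{i,b,b'}r_{ib}/(r_{ib}\zeta_1+r_{ib'}\zeta_2)$.
\end{proof}

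\subsection{The point process}\label{sec:process}
\begin{proof}[Proof of Theorem~\ref{th:Airy}]
Let $\ell_f/N^{2/3}\to t_f>0$. In \eqref{eq:Cauchy} take $\eta=N^{-2/3}$ and substitute $z_f=1+\eta u_f$. The contour tends to a pair of rays from $u=1$ into the left half-plane. The form $\ell_fz_f^{\ell_f-1}dz_f$ tends to $t_fe^{t_fu_f}du_f$ and is dominated by $Ce^{-c|u_f|}|du_f|$.

For $\chi>0$ the function $N^{-\chi}F_{g,n}$ is bounded on the contour by Lemma~\ref{lem:graphbound}. Proposition~\ref{prop:limit} with $\epsilon=N^{-1/3}$, dominated convergence and a rescaling of the $u_f$ give
\begin{equation}\label{eq:lim}
N^{-\chi}c_{g,n}(\ell_1,\dots,\ell_n)\to\sum_i\sum_{b_1,\dots,b_n}\Lambda_{g,n}(\gamma_{ib_1}t_1,\dots,\gamma_{ib_n}t_n).
\end{equation}
Here $\Lambda_{g,n}(t)=\int K_{g,n}(\sqrt{u_1},\dots,\sqrt{u_n})\prod_ft_fe^{t_fu_f}du_f/(2\pi i)$ does not depend on $p$.

For $(0,2)$ we first integrate by parts in $z_1$. By \eqref{eq:Puiseux} and \eqref{eq:stability}, $\eta\,\partial_{z_1}F_{0,2}$ is bounded on the contour, so \eqref{eq:lim} holds again. For $(0,1)$ we integrate $Nz^\ell(W(z)-W(1))$ and use \eqref{eq:W}. This gives \eqref{eq:lim} with $\Lambda_{0,1}(t)=t^{-3/2}/(2\sqrt\pi)$.

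By Proposition~\ref{prop:moments}, the terms of \eqref{eq:cumulant} with $\chi>0$ are bounded by $(C/\sqrt\chi)^\chi$ uniformly in $N$. So we may sum over $g$. The joint cumulant of the $\Tr P^{\ell_f}$ converges to
\begin{equation}\label{eq:limcum}
\sum_i\sum_{b_1,\dots,b_n}\Lambda_n(\gamma_{ib_1}t_1,\dots,\gamma_{ib_n}t_n),\qquad\Lambda_n\coloneqq\sum_g\Lambda_{g,n}.
\end{equation}

We conclude as in \cite{Sos}. Consider the point process of the numbers $N^{2/3}\log|\lambda|$, where $\lambda$ runs over the nonzero eigenvalues of $P$. Let $\nu_N^n$ be its $n$-th moment measure. For even $\ell_f$, the Laplace transform of $\nu^n_N$ at $(\ell_f/N^{2/3})_f$ is $\mathbb E\prod_f\Tr P^{\ell_f}$. Laplace transforms are convex, so they converge on all of $(0,\infty)^n$. By the continuity theorem, $\nu_N^n$ converges vaguely to a measure $\nu^n$ whose Laplace transform is the moment with cumulants \eqref{eq:limcum}.

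For $p=(x_1+2)/4$ there is a single $\gamma=1/4$, and the point process converges to $\Ai/4$. All moments of its compactly supported linear statistics are bounded, so the $\nu^n$ are the moment measures of $\Ai/4$. Hence $\Lambda_n(t_1,\dots,t_n)$ is the joint cumulant of the variables $\sum_je^{t_f\Ai_j}$. By multilinearity and independence, for general $p$ the $\nu^n$ are the moment measures of $\Xi$.

The Airy process is determinantal with a Hermitian locally trace class kernel. So the linear statistics of $\Xi$ with continuous compactly supported test functions have exponential moments, and are determined by their moments. Therefore our point process converges in law to $\Xi$. The expected number of its points above $x$ is $O(e^{-x})$ uniformly in $N$, so its $M$ largest points converge too. By Remark~\ref{rem:gaps}, with probability tending to $1$ these come from $\lambda_1,\dots,\lambda_M$. Finally, $\log\lambda\sim\lambda-1$ as $\lambda\to1$.
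\end{proof}

\subsection{The lower bound for the norm}\label{sec:lower}
\begin{proof}[End of the proof of Theorem~\ref{th:rate}]
We again work with $p^*p/\|p(s)\|^2$, and no longer assume regularity. Since $W$ is algebraic and $1\in\Sigma$, we have $\mu([1-\delta,1])\asymp\delta^\alpha$ for some $\alpha\ge0$. If $\alpha\ge3/2$, the edge is regular and \eqref{eq:W} gives $\alpha=3/2$. So in all cases $\int x^\ell d\mu\ge c\,\ell^{-3/2}$.

Take $\ell=\lfloor N^{2/3-\epsilon/2}\rfloor$ with $\epsilon$ small. By \eqref{eq:mean}, $\mathbb E\Tr P^\ell\ge cN^{3\epsilon/4}-O(1)$. On $\cC_{1/\ell}$ the spectral radius of $T_{z,z'}$ is at most $1-c\ell^{-1/2}$, so $F_{0,2}=O(\log\ell)$ there. With Proposition~\ref{prop:moments} this gives $\operatorname{Var}\Tr P^\ell=O(\log N)$. Hence $\Tr P^\ell\ge1$ with probability tending to $1$, and then
\[
\|P\|\ge(DN)^{-1/\ell}\ge1-\log(DN)/\ell=1-o(N^{-2/3+\epsilon}).
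\]
The matching upper bound follows from \eqref{eq:tail}.
\end{proof}

\subsection{Examples}
\begin{proof}[Proof of Corollary~\ref{cor:pencil}]
Take $L=z-p$, so that $J=1$, and let $E=\max\Sigma$. For $z>E$ we have $m(z)>0$, and \eqref{eq:Dyson} gives $\tr\big(m(z)\sum_ja_j^2\big)\le\tr(z-a_0)$. The hypothesis excludes a common kernel of $a_1,\dots,a_d$, so $m(z)$ is bounded as $z\downarrow E$.

Differentiate \eqref{eq:Dyson} once and twice, and pair the results with $m''$ and $m'$ respectively. Comparing the two identities gives
\[
W''=2\tr\big((-m^{-1}m')^3\big)\ge c\,|W'|^3,
\]
where we used $-m'\ge0$ and the boundedness of $m>0$. Hence $|W'(z)|^{-2}\ge2c(z-E)$, and $\mu([E-\delta,E])\le4\delta^2|W'(E+\delta)|=O(\delta^{3/2})$. So the edge is regular.

The tuple $A(E)$ is conjugate to the Hermitian tuple $m(E)^{1/2}a_jm(E)^{1/2}$, which by hypothesis has no nontrivial invariant subspace. By Lemma~\ref{lem:algebra}, $\Xi$ is a single rescaled Airy process.
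\end{proof}

\begin{example}
The anticommutator $G_1G_2+G_2G_1$ has the same law as $G_1^2-G_2^2$. For the latter take $p_0=0$, $u=\binom{x_1}{x_2}$ and $Q=\diag(1,-1)$. By symmetry $m(z)$ is diagonal, and \eqref{eq:Dyson} gives
\[
m(z)=\diag\Big(W,\frac1{1-W},\frac{-1}{1+W}\Big),\qquad z=\frac1W+\frac{2W}{1-W^2}.
\]
On $0<W<1$ the last function has a nondegenerate minimum $E=\sqrt{(11+5\sqrt5)/2}$, so the top edge is regular. The matrices $A_1(E)$ and $A_2(E)$ generate $\Mat_3$. Hence the largest eigenvalue has Tracy--Widom fluctuations.
\end{example}

\begin{thebibliography}{ABDKS}
\bibitem[ABDKS]{ABDKS} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{A universal formula for the $x-y$ swap in topological recursion}, arXiv:2212.00320.
\bibitem[AEKS]{AEKS} J.~Alt, L.~Erd\H os, T.~Kr\"uger, D.~Schr\"oder, \emph{Correlated random matrices: band rigidity and edge universality}, Ann. Probab. 48 (2020).
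\bibitem[And]{And} G.~W.~Anderson, \emph{Convergence of the largest singular value of a polynomial in independent Wigner matrices}, Ann. Probab. 41 (2013).
\bibitem[BC]{BC} C.~Bordenave, B.~Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).
\bibitem[BCG]{BCG} G.~Borot, S.~Charbonnier, E.~Garcia-Failde, \emph{Topological recursion for fully simple maps from ciliated maps}, arXiv:2106.09002.
\bibitem[BCGLS]{BCGLS} G.~Borot, S.~Charbonnier, E.~Garcia-Failde, F.~Leid, S.~Shadrin, \emph{Functional relations for higher-order free cumulants}, arXiv:2112.12184.
\bibitem[BGF]{BGF} G.~Borot, E.~Garcia-Failde, \emph{Simple maps, Hurwitz numbers, and topological recursion}, Comm. Math. Phys. 380 (2020).
\bibitem[BDKS]{BDKS} B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{Generalised ordinary vs fully simple duality for $n$-point functions and a proof of the Borot--Garcia-Failde conjecture}, Comm. Math. Phys. 402 (2023).
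\bibitem[CGvH]{CGvH} C.-F.~Chen, J.~Garza-Vargas, R.~van Handel, \emph{A new approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.
\bibitem[CMSS]{CMSS} B.~Collins, J.~Mingo, P.~\'Sniady, R.~Speicher, \emph{Second order freeness and fluctuations of random matrices III. Higher order freeness and free cumulants}, Doc. Math. 12 (2007).
\bibitem[DMS]{DMS} S.~Demko, W.~Moss, P.~Smith, \emph{Decay rates for inverses of band matrices}, Math. Comp. 43 (1984).
\bibitem[DMB]{DMB} M.~Diaz, J.~Mingo, S.~Belinschi, \emph{On the global fluctuations of block Gaussian matrices}, Probab. Theory Related Fields 176 (2020).
\bibitem[FS]{FS} O.~Feldheim, S.~Sodin, \emph{A universality result for the smallest eigenvalues of certain sample covariance matrices}, Geom. Funct. Anal. 20 (2010).
\bibitem[FKN]{FKN} J.~Fronk, T.~Kr\"uger, Y.~Nemish, \emph{Norm convergence rate for multivariate quadratic polynomials of Wigner matrices}, J. Funct. Anal. 287 (2024).
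\bibitem[HT]{HT} U.~Haagerup, S.~Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
\bibitem[vH]{vH} R.~van Handel, \emph{The strong convergence phenomenon}, arXiv:2507.00346.
\bibitem[HLW]{HLW} A.~Hock, J.~Lindner, R.~Wulkenhaar, \emph{Universal $x$-$y$ duality in equivariant topological recursion and quartic Kontsevich model}, arXiv:2611.08018.
\bibitem[Kon]{Kon} M.~Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Comm. Math. Phys. 147 (1992).
\bibitem[Lin]{Lin} G.~Lindblad, \emph{A general no-cloning theorem}, Lett. Math. Phys. 47 (1999).
\bibitem[Lio]{Lio} L.~Lionni, \emph{From higher order free cumulants to non-separable hypermaps}, arXiv:2212.14885.
\bibitem[LWZ]{LWZ} D.-Z.~Liu, D.~Wang, L.~Zhang, \emph{Bulk and soft-edge universality for singular values of products of Ginibre random matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016).
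\bibitem[NS]{NS} A.~Nica, R.~Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge University Press, 2006.
\bibitem[Ok]{Ok} A.~Okounkov, \emph{Random matrices and random permutations}, Int. Math. Res. Not. (2000).
\bibitem[Par]{Par} F.~Parraud, \emph{Asymptotic expansion of smooth functions in polynomials in deterministic matrices and iid GUE matrices}, Comm. Math. Phys. 399 (2023).
\bibitem[Sos]{Sos} A.~Soshnikov, \emph{Universality at the edge of the spectrum in Wigner random matrices}, Comm. Math. Phys. 207 (1999).
\bibitem[TW]{TW} C.~Tracy, H.~Widom, \emph{Level-spacing distributions and the Airy kernel}, Comm. Math. Phys. 159 (1994).
\end{thebibliography}

\end{document}
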